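\documentclass[11pt]{article}

\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\Lg}{Lg}

\begin{document}

\title{Optimal Trade-Offs Between Adaptivity and Cell Probes\\ for Predecessor Search}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Larsen, Pagh, Persiano, Pitassi, Yeo and Zamir determined the cell probe complexity of non-adaptive dictionaries. For dictionaries, a second round of probes already gives constant query time. We study predecessor search, where every further round helps, and determine by how much.

For $n$ keys from $[u]$ stored in $s$ words, we first show that $O(\lg(u/n)/\lg(s/n))$ non-adaptive probes suffice, so predecessor search is no harder than membership. For colored predecessor search in a polynomial universe with $r\ge 2$ rounds, we show that the optimal deterministic number of probes per round is $\Theta\big((\lg(u/n)/\lg(sw/n))^{1/(r-1)}\big)$, where $w$ is the word size and the constants do not depend on $r$. With randomization the exponent is $1/r$, so randomness is worth exactly one round. Finally, for all universe sizes, word sizes and space bounds, we determine up to a constant factor the number of rounds needed with $t$ parallel probes. The case of constant $t$ gives a short new proof of the deterministic and the randomized lower bounds of P\u{a}tra\c{s}cu and Thorup. Our main tool is a planted form of cell sampling, which eliminates a whole round of probes at once.
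\end{abstract}

\newpage

\section{Introduction}
In the static predecessor problem we store a set of $n$ keys from $[u]=\{0,\dots,u-1\}$, each with a value in $[u]$. A query $x\in[u]$ asks for the largest key that is at most $x$, and for its value. In the \emph{colored} version the values are single bits, and only the bit is returned (say $0$ if there is no predecessor). The problem contains the membership and dictionary problems as special cases.

The classic solution is the van Emde Boas tree~\cite{vEB77}, which answers a query with $O(\lg\lg u)$ probes and fits in linear space when combined with hashing~\cite{Wil83}. It performs a binary search over the prefixes of $x$, so each step must wait for the previous one.

\subsection{Adaptivity and Predecessor Search}
Waiting is the dominant cost when memory is remote, when many cells can be fetched in parallel, or when queries are evaluated under encryption. With this motivation, Larsen et al.~\cite{LPP23} settled the role of adaptivity for dictionaries: one round of probes requires $\Theta(\lg(u/n)/\lg(s/n))$ probes in the standard parameter range, and two rounds require only $O(1)$. We ask the same question for an arbitrary number of rounds.

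\medskip\noindent{\bf The Cell Probe Model.}
A data structure has $s$ cells of $w$ bits, and only probes to cells are charged~\cite{Yao81}. In an \emph{$(r,t)$-data structure}, a query runs in $r$ rounds of at most $t$ probes each. The addresses in a round may depend on the query and on the contents read in earlier rounds. Thus $r=1$ is the non-adaptive model and $t=1$ is the usual one. A randomized data structure may err with probability $1/3$ on each input and query. Our lower bounds allow the construction and the query to share random bits. Our upper bounds do not use this.

Throughout, $n$ and $u\ge 2n$ are powers of two, $w\ge\lg u$, and $C_0n\le s\le 2^w$ for a large constant $C_0$. We write
$$
\ell=\lg(u/n)\qquad\text{and}\qquad a=\lg(sw/n).
$$

\medskip\noindent{\bf Previous Work.}
After a long line of work~\cite{Ajt88,FW93,MNSW98,BF02,SV08}, P\u{a}tra\c{s}cu and Thorup~\cite{PT06} found the optimal number of probes under unlimited adaptivity. With $\Lg x=\lceil\lg(x+2)\rceil$ and $\lambda=\Lg(\lg u/a)$, it is $\Theta(1+\tau)$, where
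\begin{equation}\label{eq:tau}
\tau=\min\left\{\frac{\lg n}{\lg w},\ \ \Lg\frac{\ell}{a},\ \ \frac{\lambda}{\Lg(\lambda a/\lg n)},\ \ \frac{\lambda}{\Lg\big(\lambda/\Lg(\lg n/a)\big)}\right\}.
\end{equation}
A second paper extended the lower bound to randomized queries~\cite{PT07}. These bounds count probes one at a time. For an $(r,t)$-data structure they give only $rt=\Omega(\tau)$, which says nothing once $t\ge\lg\lg u$.

For non-adaptive queries, Brody and Larsen~\cite{BL15} gave a dynamic predecessor structure with $O(\lg u)$ probes and space $\Theta(u)$. Dynamic lower bounds appear in~\cite{BBK17,RR18}. Looking up every prefix of $x$ in the dictionary of~\cite{LPP23} gives linear space, but costs $O(\lg^2u)$ probes.

Snir~\cite{Sni85} determined the complexity of parallel search in a sorted table, where the layout of memory is fixed. Bille, G{\o}rtz and Stordalen~\cite{BGS22} obtained constant time and linear space with $w$ parallel probes. The closest lower bound is due to Liu, Pan and Yin~\cite{LPY16}, who introduced rounds as above. They proved a trade-off for approximate nearest neighbor search, by way of longest prefix matching, that is tight for a constant number of rounds. Their proof goes through communication complexity and applies to polynomial space. Such a proof cannot give a super-constant bound when $u=n^{O(1)}$, since a query then fits in $O(1)$ addresses.

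\medskip\noindent{\bf Our Contribution.}
We begin with one round.

\begin{theorem}\label{thm:one}
The predecessor problem has a deterministic non-adaptive data structure with $s$ cells and $t=O(1+\ell/\lg(s/n))$ probes.
\end{theorem}

For $w=O(\ell)$ and $n\ge w$, this matches the lower bound of~\cite{LPP23}, which holds already for membership. Our main theorem covers every larger number of rounds.

\begin{theorem}\label{thm:rounds}
Let $u\le n^c$ and $r\ge2$. The least $t$ for which colored predecessor search has a deterministic $(r,t)$-data structure is
$$
\Theta\big((1+\ell/a)^{1/(r-1)}\big).
$$
For randomized data structures, the least $t$ is $O((1+\ell/a)^{1/r})$ and $\Omega(r^{-1}(1+\ell/a)^{1/r})$. The hidden constants depend only on $c$.
\end{theorem}

For example, let $u=n^2$, $w=\Theta(\lg n)$ and $s=\Theta(n)$. The optimal deterministic number of probes with $1,2,3,4,\dots$ rounds is then of order
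$$
\lg n,\qquad \frac{\lg n}{\lg\lg n},\qquad \Big(\frac{\lg n}{\lg\lg n}\Big)^{1/2},\qquad \Big(\frac{\lg n}{\lg\lg n}\Big)^{1/3},\qquad\dots
$$
The second round, which makes dictionaries trivial, is almost useless here. Every later round gives a polynomial improvement. For each fixed $r\ge2$, randomized queries with $r$ rounds have the same complexity as deterministic queries with $r+1$ rounds.

\subsection{Parallel Search for All Parameters}
We may also fix $t$ and minimize $r$. Parallel probes can clearly turn the binary search of van Emde Boas into a $t$-ary search. In large universes one could hope to gain more by combining them with fusion trees~\cite{FW93} or with the methods of Beame and Fich~\cite{BF02}.

\medskip\noindent{\bf Our Contribution.}
No such combination gains more than a constant factor.

\begin{theorem}\label{thm:all}
For all $n,u,w,s$ and $t\ge2$, the least $r$ for which colored predecessor search has an $(r,t)$-data structure, deterministic or randomized, is
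$$
\Theta\left(1+\min\left\{\tau,\ \frac{\lg(1+\ell/a)}{\lg t}\right\}\right).
$$
\end{theorem}

We use only the upper bound of~\cite{PT06}. The case $t=2$ therefore gives a new, common proof of the lower bounds of~\cite{PT06} and~\cite{PT07}.

\section{Non-Adaptive Predecessor Search}
All our data structures use the same trie. Fix an integer $1\le\beta\le\ell$, and let $B=2^\beta$ and $h=\lceil\ell/\beta\rceil$. The first $\lg n$ bits of a key select one of $n$ roots, which have depth $0$. The other bits, padded with zeros, form $h$ digits in base $B$ and select a leaf. A node counts as its own ancestor, and is \emph{empty} if it has no input key below it.

Call a node \emph{special} if it is a root or has at least two non-empty children. There are at most $2n$ special nodes. The \emph{record} of a node $v$ consists of the largest key below $v$ and the largest key to the left of $v$, with their values, when these keys exist. Names of nodes and records have $O(w)$ bits.

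\begin{lemma}\label{lem:record}
Let $v$ be the deepest special ancestor of $x$, and let $v'$ be the child of $v$ on the path to $x$. Then $x$ and the record of $v'$ determine the answer to the query $x$.
\end{lemma}
\begin{proof}
If $v'$ has two or more keys below it, their lowest common ancestor is special, and so is not an ancestor of $x$. Hence, in every case, $x$ is either smaller than all keys below $v'$ or at least as large as all of them.
\end{proof}

It thus suffices to store the records of all children of special nodes. An expander as in~\cite{LPP23} would give each node a logarithmic number of candidate cells. We give each node only three, and let a record use the cells of any ancestor of its node. Call a set of nodes \emph{closed} if it contains all ancestors of its members. There are few closed sets, so constant degree is enough for them to expand.

\begin{lemma}\label{lem:closed}
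Let $N=2nB$ and $m\ge 7N\sqrt B$. There is a map $\Gamma$ giving each node at most three elements of $[m]$, such that $|\Gamma(F)|\ge|F|$ for every closed set $F$ of at most $N$ nodes.
\end{lemma}

\noindent{\bf Predecessor Search from Expansion of Closed Sets.}
Divide the memory into $m=\Omega(s)$ slots, each large enough for a name and a record. Take the largest $\beta\le\ell$ with $m\ge14nB^{3/2}$. Then $h=O(1+\ell/\lg(s/n))$.

\textit{Construction.}
Join each of the at most $N$ children of special nodes to the slots of all its ancestors. Find a matching that covers these children, and write each name and record in the matched slot. Mark all other slots as unused.

\textit{Querying.}
Read the slots of all $h+1$ ancestors of $x$. Among the records found that belong to ancestors of $x$, use the deepest.

\textit{Analysis.}
Let $Q$ be a set of children of special nodes. Their ancestors include a closed set of exactly $|Q|$ nodes, so $Q$ is joined to at least $|Q|$ slots. By Hall's theorem, the matching exists. The query sees the stored record of every ancestor of $x$, so it is correct by Lemma~\ref{lem:record}. It makes $O(h)$ probes, at addresses that depend only on $x$. This proves Theorem~\ref{thm:one}, given Lemma~\ref{lem:closed}.

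\begin{proof}(Lemma~\ref{lem:closed})
A closed set $F$ of size $j$ can be encoded by a search. Start with the roots in a queue. For each node removed from the queue, write one bit saying whether it is in $F$, and if so, add its children. This writes at most $n+jB$ bits, of which $j$ are ones. So there are at most $\binom{n+jB}{j}\le(e(n/j+B))^j$ such sets.

Choose three independent uniform slots for each node. The $3j$ choices of $F$ fit inside some set of $j$ slots with probability at most $\binom mj(j/m)^{3j}\le(ej^2/m^2)^j$. The probability that some $F$ fails is therefore at most
$$
\sum_{j=1}^N\left(\frac{e^2(nj+Bj^2)}{m^2}\right)^j\le\sum_{j\ge1}\left(\frac{2e^2}{49}\right)^j<1.\qedhere
$$
\end{proof}

\section{Searching in Several Rounds}
We now prove the upper bounds in Theorems~\ref{thm:rounds} and~\ref{thm:all}. They hold for every $u$. We need a standard two-round dictionary.

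\begin{lemma}\label{lem:dict}
Any $N$ entries of $O(w)$ bits, with distinct names from a universe of size $U=u^{O(1)}$, can be stored in $O(N)$ cells such that, once a fixed header of $O(1)$ cells has been read, a lookup takes one round of $O(1)$ probes.
\end{lemma}
\begin{proof}
Give each name three random slots out of $m=5N$. As above, a fixed set of $N$ names violates Hall's condition with probability at most $\sum_{j\ge1}\binom Nj(ej^2/m^2)^j\le\sum_{j\ge1}(e^2/25)^j<1/2$. So some list of $\lceil N\lg U\rceil+1$ such maps contains a good map for every set. The header holds its index.
\end{proof}

Use the trie with $\beta=\min\{\ell,\lfloor a\rfloor-c_1\}$ for a large constant $c_1$. Then $h=O(1+\ell/a)$, and $O(n+nB/w)$ entries fit in $s$ cells. Let $d^*$ be the depth of the deepest special ancestor of the query $x$.

\medskip\noindent{\bf Deterministic Queries.}
Let $q\ge2$ be the least integer with $q^{r-1}\ge h$. We search for $d^*$ using a $q$-ary form of the z-fast trie of Belazzougui et al.~\cite{BBPV09}. For a special node $v$ that is not a root, let $I(v)$ be the interval of depths from its closest special proper ancestor (excluded) to $v$ (included). Among the depths in $I(v)$ that are divisible by the highest power of $q$, take the smallest. The ancestor of $v$ at that depth is the \emph{handle} of $v$. Handles are distinct, since $v$ is the first special node reached by walking down from its handle through non-empty nodes.

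\textit{Construction.}
Store three kinds of entries in the dictionary of Lemma~\ref{lem:dict}.
\begin{enumerate}
\item For each non-empty child of a special node, its record.
\item For each special node and each of its $\lceil B/w\rceil$ groups of at most $w$ consecutive children, a word that gives the answer bit for each empty child in the group.
\item For each handle, the name of its special node.
\end{enumerate}
There are $O(n+nB/w)$ entries.

\textit{Querying.}
Round 1 reads the header. Let $d$ be the largest depth of a special ancestor of $x$ found so far, initially $0$. For $j=r-1,r-2,\dots,2$, spend one round as follows. Put $d_0=q^j\lfloor d/q^j\rfloor$, look up as handles the ancestors of $x$ at depths $d_0+iq^{j-1}$ for $0<i<q$, and update $d$ from those returned nodes that are ancestors of $x$. Depths that do not exist are skipped.

The last round tries the $q$ depths $d'$ with $\lfloor d'/q\rfloor=\lfloor d/q\rfloor$. For each, it looks up the relevant entry of the second kind for the ancestor of $x$ at depth $d'$, and the entry of the first kind for the ancestor at depth $d'+1$.

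\textit{Analysis.}
We claim that $\lfloor d/q^j\rfloor=\lfloor d^*/q^j\rfloor$ before step $j$, where the last round counts as $j=1$. This holds for $j=r-1$ since $d^*<h$. Assume it for some $j\ge2$, and put $d_1=q^{j-1}\lfloor d^*/q^{j-1}\rfloor$. If $d\ge d_1$, the claim for $j-1$ already holds. Otherwise let $v$ be the special ancestor of $x$ with $d_1\in I(v)$. Then $I(v)\subseteq(d,d^*]\subseteq(d_0,d_0+q^j)$. So $I(v)$ contains a multiple of $q^{j-1}$ and none of $q^j$, and the handle of $v$ is looked up. Afterwards $d\ge d_1$, as required.

The last round therefore tries $d^*$. It is the largest depth tried that has an entry of the second kind. If the next node on the path to $x$ is empty, that entry gives the answer. If not, its record does, by Lemma~\ref{lem:record}. We use $r$ rounds of $O(q)$ probes, as claimed in Theorem~\ref{thm:rounds}.

For Theorem~\ref{thm:all}, take $r=2+\lceil\lg h/\lg t\rceil$, so that $q\le t$, and split each round into $O(1)$ rounds of $t$ probes. The bound $O(1+\tau)$ is the sequential deterministic data structure of~\cite{PT06}.

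\medskip\noindent{\bf Randomized Queries.}
Random bits let us make use of the first round. Buhrman et al.~\cite{BMRV02} showed that, for any constant error probability, a set of at most $n$ elements of a universe of size $U$ can be stored in $O(n\lg U)$ bits so that a randomized membership query reads one bit. We take error $1/400$.

Now let $q\ge2$ be the least integer with $q^r\ge h$. Call a depth \emph{coarse} if it is a positive multiple of $q^{r-1}$. There are at most $q$ coarse depths. A node at a coarse depth is \emph{heavy} if it has more than $q$ keys below it, and \emph{light} otherwise. There are at most $n$ heavy nodes.

\textit{Construction.}
Store the heavy nodes with the scheme of~\cite{BMRV02}. Declare them special as well, and build the dictionary above. Lemma~\ref{lem:record} and the analysis are unaffected. For each non-empty light node with no light proper ancestor, add at most $q+1$ numbered entries, holding its keys and the largest key to its left, with their colors. These nodes have disjoint sets of keys, so this adds $O(n)$ entries.

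\textit{Querying.}
In round 1, read the header and independently test each coarse ancestor of $x$ for being heavy. The true answers have the form $1\cdots10\cdots0$. Take a string of this form closest to the observed one. Let $d$ be the depth of its last one, or $0$ if there is none. Continue with rounds $2,\dots,r$ of the deterministic query from this $d$. In round 2, also look up the numbered entries of the ancestor at depth $d+q^{r-1}$. If they exist, answer from them.

\textit{Analysis.}
At most two strings of the right form differ from the true one in $j$ places. Such a string is chosen only if at least half of those $j$ tests err, which has probability at most $2^j400^{-j/2}=10^{-j}$. So $d$ is correct with probability at least $7/9$. In that case, if the numbered entries exist, they determine the answer. If they do not, then $x$ has no non-empty ancestor at depth $d+q^{r-1}$. Hence $d\le d^*<d+q^{r-1}$, which is the claim needed for $j=r-1$. Again we use $r$ rounds of $O(q)$ probes.

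\section{Lower Bounds for Predecessor Search}
Cell sampling~\cite{PTW10} keeps each cell with probability $p$. A round of $t$ probes then survives with probability only $p^t$. This is enough for one round, where the input can be chosen after the sample~\cite{LPP23}. It is too little for later rounds, whose addresses depend on the input.

Instead we \emph{plant} the cells of a random query in the sample. The resulting set carries at most $t\lg(1/p)$ bits of information about that query. If the query is cut into many more than $t$ blocks, the set says little about a typical block. A few planted samples then serve most values of that block, provided that we may choose the later blocks. In predecessor search we may, because the later blocks do not affect the answer.

Our hard instances, and the idea of revealing a few cells at each step, follow~\cite{Ajt88,MNSW98,PT06}. The use of rejection sampling is in the spirit of message compression~\cite{CR04}. Planting a set in a random sample is also used in proofs of the spread lemma~\cite{MNSZ22}.

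\medskip\noindent{\bf Planted Cell Sampling.}
All measures are non-negative and live on finite sets, and $\nu(f)=\sum_\omega\nu(\omega)f(\omega)$. A \emph{$p$-sample} contains each cell independently with probability $p\in(0,1)$.

Let $\Omega$ be a set of \emph{states}. Each state $\omega$ has a string in $\Sigma^b$, made of $b$ blocks, and a set $\Gamma(\omega)$ of at most $t$ cells. Let $\mu$ be a probability distribution on $\Sigma^b$ with $\mu\le2^\Delta|\Sigma|^{-b}$. Let $\rho$ be a measure on $\Omega$ whose marginal on strings is at most $\mu$.

A \emph{random cut} $y$ consists of the first $j-1$ blocks of a string drawn from $\mu$, where $j$ is uniform in $\{1,\dots,b\}$. Write $\mu(y)$ and $\rho(y)$ for the mass with prefix $y$. Let $\rho_y$ be the restriction of $\rho$ to states with prefix $y$, divided by $\mu(y)$. Then $\rho_y$ has mass at most $1$, and $\E_y\rho_y=\rho$. For a measure $\nu$ on such states and $z\in\Sigma$, write $\nu(z)$ for the mass of the states whose $j$th block is $z$.

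\begin{lemma}\label{lem:plant}
Let $\eps,\theta\in(0,1)$ and $M\ge2$ satisfy
\begin{equation}\label{eq:plant}
\eps b\lg M\ \ge\ \Delta+t\lg(1/p)+(b+1)\lg(1/\theta).
\end{equation}
Then there are measures $\rho_y^+\le\rho_y$ with the following properties.
\begin{enumerate}
\item[(a)] $\E_y\,\rho_y^+(f)\ge(1-\eps)\rho(f)-(b+2)\theta$ for every $f:\Omega\to[0,1]$.
\item[(b)] $\rho_y^+(z)\le M/|\Sigma|$ for all $y$ and $z$.
\item[(c)] Fix $y$ with $\rho_y\ne0$. Let $W_1,\dots,W_K$ be independent, each the union of a $p$-sample and $\Gamma(\omega)$, for an independent $\omega$ drawn proportionally to $\rho_y$. These sets determine a measure $\rho'$, supported on states with $\Gamma(\omega)\subseteq W_1\cup\dots\cup W_K$, such that always $\rho'(z)\le\rho_y^+(z)$ for all $z$, and
$$
\E\rho'=\big(1-(1-\theta/M)^K\big)\rho_y^+.
$$
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P$ be the law of a $p$-sample. The joint measure of a state and its planted sample is
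$$
\pi(\omega,W)=\rho(\omega)\,P(W)\,p^{-|\Gamma(\omega)|}\cdot\mathbf 1[\Gamma(\omega)\subseteq W].
$$
For a prefix $y$, let $\pi(y,W)$ be the sum over states with that prefix. For a pair $(\omega,W)$ in the support of $\pi$ and $0\le j\le b$, define $Z_j=|\Sigma|^j\pi(y_j,W)/P(W)$, where $y_j$ is the first $j$ blocks of the string of $\omega$. Note that $Z_b\le2^\Delta p^{-t}$.

Call the pair \emph{exceptional} if $Z_0<\theta$, or if $Z_j<\theta Z_{j-1}$ for some $j$. The first event has mass at most $\sum_W\theta P(W)=\theta$. For each $j$, the second has mass at most $\sum_{y,z,W}\theta\pi(y,W)/|\Sigma|\le\theta$, where $y$ ranges over $\Sigma^{j-1}$ and $z$ over $\Sigma$. So exceptional pairs have mass at most $(b+1)\theta$. If any other pair has $g$ indices with $Z_j>MZ_{j-1}$, then $\theta^{b+1}M^g\le Z_b\le2^\Delta p^{-t}$. By~\eqref{eq:plant}, $g\le\eps b$.

For a cut $y$ of $j-1$ blocks, restrict $\pi$ to the pairs with prefix $y$ and $Z_j\le MZ_{j-1}$, and divide by $\mu(y)$. Then delete every value $z$ of the $j$th block whose remaining mass is below $\theta/|\Sigma|$. This deletes mass at most $\theta$. Call the result $\pi_y$, and let $\rho_y^+$ be its marginal on $\Omega$. Before the deletion, each non-exceptional pair is kept for at least a $1-\eps$ fraction of the indices $j$. This gives~(a).

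The law of each $W_i$ is $Q(W)=\pi(y,W)/\rho(y)$. The condition $Z_j\le MZ_{j-1}$ depends only on $(y,z,W)$. Together with $\rho(y)\le\mu(y)$, it gives
$$
\pi_y(z,W)\le\frac{M\,\pi(y,W)}{|\Sigma|\,\mu(y)}\le\frac{M}{|\Sigma|}\,Q(W).
$$
Summing over $W$ gives~(b). For a value $z$ that was not deleted, we also get $\pi_y(W\mid z)\le(M/\theta)Q(W)$.

For each such $z$, run the following procedure. Go through $W_1,\dots,W_K$, and accept $W_i$ with probability $\theta\pi_y(W_i\mid z)/(MQ(W_i))$. At the first accepted set $W$, output a state drawn from $\pi_y(\cdot\mid z,W)$. Over the choice of the sets, each trial succeeds with probability exactly $\theta/M$, and an accepted set has law $\pi_y(\cdot\mid z)$. Hence
$$
\rho'(\omega)=\sum_z\rho_y^+(z)\Pr[\text{the procedure for $z$ outputs }\omega\mid W_1,\dots,W_K]
$$
satisfies~(c).
\end{proof}

When $\rho_y=0$, we plant nothing and put $\rho'=0$.

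\medskip\noindent{\bf The Hard Instances.}
Fix $R\ge0$ and positive integers $d_1,\dots,d_R$ and $b_1,\dots,b_R$. Define
$$
L_0=0,\qquad L_i=b_i(d_i+L_{i-1}),\qquad N_i=n/2^{d_1+\dots+d_i},\qquad \alpha_i=\lg(sw/N_i)=a+d_1+\dots+d_i.
$$
From now on, nodes are bit strings, and a query is \emph{below} each of its prefixes. We start from $N_R$ fixed nodes of level $R$. They have length at most $\lg u-L_R$, and none is a prefix of another.

For a query below a node $v$ of level $i$, the $L_i$ bits after $v$ are the \emph{window} of $v$. If $i\ge1$, the window consists of $b_i$ blocks from $\Sigma=\{0,1\}^{d_i+L_{i-1}}$. Each such node independently draws a random cut $y_v$, with $\mu$ uniform. Its children, of level $i-1$, are the strings $vy_v\sigma$ for $\sigma\in\{0,1\}^{d_i}$. So the block after the cut consists of the index $\sigma$ of a child followed by the window of that child.

The $n$ nodes of level $0$ are the \emph{leaves}. Each leaf, padded with zeros, is an input key and gets an independent uniform color. The answer to any query below a leaf is the color of that leaf.

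We require parameters $0<\eps\le1/2$ and $0<\eta\le w^{-2}$ such that, for all $i$,
\begin{equation}\label{eq:cond}
\eps d_i\ge40\lg(1/\eta),\qquad \eps b_id_i\ge4t\alpha_i,\qquad d_1+\dots+d_R\le\tfrac12\lg n,\qquad n\ge\eta^{-80}.
\end{equation}
If $R\ge1$, the last condition follows from the others. The conditions imply $N_i\ge\eta^{-40}$, $w\ge160$ and $t\le b_i\le w$.

\medskip\noindent{\bf Simulating the Queries.}
Fix a deterministic $(r,t)$-data structure, which may answer some queries wrongly. A state is now a pair $(x,k)$, standing for a query $x$ that has completed $k\le r$ rounds.

\begin{definition}
A \emph{snapshot} at level $i$ is a set of cells with their contents, together with a measure $\rho_v$ for each node $v$ of level $i$, on states $(x,k)$ with $x$ below $v$, such that:
\begin{enumerate}
\item the marginal of $\rho_v$ on the window of $v$ is at most the uniform distribution;
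\item for $(x,k)$ in the support of $\rho_v$, the first $k$ rounds of query $x$ probe only cells of the snapshot.
\end{enumerate}
\end{definition}

A snapshot determines the set $\Gamma(x,k)$ of cells probed in round $k+1$, which is empty if $k=r$. Our snapshots are random. They may depend on the whole instance and on further coins, and their contents always agree with the memory. We call a random snapshot at level $i$ \emph{short} if, for each fixing of the cuts at levels above $i$, it takes at most $2^{\eta^3N_i}$ values. Its \emph{potential} is
$$
\Phi_i=\frac1{N_i}\sum_v\rho_v(\varphi_i),\qquad\text{where}\quad\varphi_i(x,k)=\Pr[k+\Bin(i,1-\eps)\ge r].
$$

\begin{lemma}\label{lem:main}
Assume~\eqref{eq:cond}.
\begin{enumerate}
\item[(i)] If the data structure never errs, then every short snapshot at level $R$ has $\E\Phi_R\le(5R+2)\eta$.
\item[(ii)] Suppose it errs with probability at most $1/3$ on a random instance and a uniform query below a uniform leaf. Then $\Pr[\Bin(R,1-\eps)\ge r]<3/4$.
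\end{enumerate}
\end{lemma}
\begin{proof}
We turn a short snapshot at level $i\ge1$ into a short snapshot at level $i-1$ with $\E\Phi_{i-1}\ge\E\Phi_i-5\eta$.

\textit{The step.}
Apply Lemma~\ref{lem:plant} to each $\rho_v$, where the string of a state is its window, with
$$
\Delta=0,\qquad p=N_i/s,\qquad\theta=\eta^3,\qquad M=2^{d_i/2},\qquad K=\lceil2^{d_i/2}/\eta^4\rceil.
$$
By~\eqref{eq:cond}, $\eps b_id_i/4$ is at least $t\lg(1/p)$ and at least $(b_i+1)\lg(1/\theta)$. So~\eqref{eq:plant} holds. Also $(b_i+2)\theta\le\eta$ and $(1-\theta/M)^K\le\eta$.

Draw $K$ independent $p$-samples, \emph{shared by all nodes}. Each node $v$ plants its own $K$ states in copies of them, using the cut $y=y_v$, and obtains a measure $\rho'$. Add all sampled and planted cells to the snapshot. In $\rho'$, replace each $k$ by $\min\{k+1,r\}$, and put
$$
\nu_v=\rho'+(\rho_y-\rho_y^+).
$$
Then $\nu_v(z)\le\rho_y(z)\le1/|\Sigma|$. Give each child of $v$ the part of $\nu_v$ below it, multiplied by $2^{d_i}$. This is a snapshot at level $i-1$, and the measures of the children of $v$ average to $\nu_v$. There is one exception. If the total size of the $p$-samples exceeds $KN_i/\eta$, which has probability at most $\eta$, we add no cells and set all measures to zero.

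\textit{Shortness.}
Given the cuts, the new snapshot is determined by the old one, by the $p$-samples, and by the $KN_i$ planted sets, all with their contents. Since $K\le2^w$ and $t,w\le1/\eta$, the new information can be written in at most
$$
8wKN_i/\eta\ \le\ 16\cdot2^{-d_i/2}\eta^{-6}N_{i-1}\ \le\ \eta^3N_{i-1}/2
$$
bits. Also $\eta^3N_i\le\eta^3N_{i-1}/2$, so the new snapshot is short.

\textit{Potential.}
Let $f(x,k)=\varphi_{i-1}(x,k+1)-\varphi_{i-1}(x,k)\in[0,1]$, so that $\varphi_i=\varphi_{i-1}+(1-\eps)f$. For each node put $G_v=\rho_y(\varphi_{i-1})+\rho_y^+(f)\in[0,1]$. Given the instance and the old snapshot, the expectation of $\Phi_{i-1}$ is at least the average of the $G_v$ minus $2\eta$.

Fix the cuts above level $i$, and consider any one possible value of the old snapshot. For this value, the $G_v$ are functions of the independent cuts $y_v$, and $\E G_v\ge\rho_v(\varphi_i)-\eta$ by~(a). By Hoeffding's inequality, their average is below $\Phi_i-2\eta$ with probability at most $e^{-2\eta^2N_i}$. This happens for some possible value with probability at most $2^{\eta^3N_i}e^{-2\eta^2N_i}\le\eta$. So the bound also holds for the actual snapshot, although it depends on the cuts. Altogether $\E\Phi_{i-1}\ge\E\Phi_i-5\eta$.

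\textit{The leaves.}
At level $0$, the potential is the average mass of \emph{finished} states, those with $k=r$. The snapshot determines their answers. For a leaf $v$, let $X_v\in[-1,1]$ be the finished mass whose answer equals the color of $v$, minus the finished mass whose answer does not. For a fixed value of the snapshot, the $X_v$ are independent with mean zero. By Hoeffding's inequality and a union bound as before, their average exceeds $\eta$ with probability at most $\eta$. If $\xi$ is the expected average finished mass with a wrong answer, we get $\E\Phi_0\le2\xi+2\eta$. Hence
$$
\E\Phi_R\le2\xi+(5R+2)\eta.
$$
This proves~(i).

For~(ii), start with no cells and with $\rho_v$ uniform on the states $(x,0)$ below $v$. Then $\Phi_R=\Pr[\Bin(R,1-\eps)\ge r]$. Fix an instance and ignore the counters $k$. By~(c), the expectation of $\nu_v$ over the samples of one step is at most $\rho_y$. By induction, $\E\rho_v$ is at most the uniform distribution on the queries below $v$, for every node $v$. Thus $\xi\le1/3$. Finally, $(5R+2)\eta\le7/w<1/12$.
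\end{proof}

If $L_R\le\ell$, we may take all strings of length $\lg N_R$ as the nodes of level $R$. The coins of a randomized data structure can be fixed so that the hypothesis of~(ii) holds. So there is no randomized $(r,t)$-data structure whenever~\eqref{eq:cond} holds, $L_R\le\ell$, and $\Pr[\Bin(R,1-\eps)\ge r]\ge3/4$.

\medskip\noindent{\bf Choosing the Parameters.}
For $D\ge a$ and $0<\delta\le1$, the \emph{geometric choice} is $d_i=\lceil D(1+\delta)^{i-1}\rceil$ and $b_i=b=\lceil16t/(\eps\delta)\rceil$. Summing geometric series gives
\begin{equation}\label{eq:geo}
\alpha_i\le4d_i/\delta,\qquad d_1+\dots+d_R\le2De^{\delta R}/\delta,\qquad d_1+\dots+d_R\le L_R\le4Db^R.
\end{equation}
In particular, the second condition of~\eqref{eq:cond} holds. Let $\ell'=\frac12\min\{\ell,\lg n\}$. When $u\le n^c$ we have $\ell'\ge\ell/(2c)$.

\begin{proof}(Theorem~\ref{thm:rounds}, randomized lower bound)
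Take $R=r$, $\eps=1/(4r)$, $\eta=w^{-2}$, and the geometric choice with $\delta=1$ and $D=320ra$. The first condition of~\eqref{eq:cond} holds because $a\ge\lg w$. Also $(1-\eps)^r\ge3/4$. If $L_R\le\ell'$, all remaining conditions hold and there is no data structure. Therefore $1280\,ra\,(64rt)^r>\ell'$, which gives $t=\Omega(r^{-1}(\ell/a)^{1/r})$. Trivially $t\ge1$.
\end{proof}

For deterministic queries, we remove the first two rounds at the price of a single level. The addresses in the first round do not depend on the input, so we can hide the instance among queries whose first round stays inside a small set of cells.

\begin{proof}(Theorem~\ref{thm:rounds}, deterministic lower bound)
Let $A=\lceil a\rceil$, and suppose that $A(Ct)^{r-1}\le\ell'$ for a large constant $C$. Then $r\le A$ and $A\ge4$. Put
$$
R=r-2,\qquad\eps=1/2,\qquad\eta=2^{-20A},
$$
and use the geometric choice with $\delta=1$ and $D=1600A$. Add one more level, $r-1$, with $d_{r-1}=2^{r-2}D$ and $b_{r-1}=1600\cdot2^rt$. Write $N,L,\alpha$ for $N_{r-1},L_{r-1},\alpha_{r-1}$. By~\eqref{eq:geo},
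$$
t\alpha\le Ab_{r-1}\qquad\text{and}\qquad L\le5b_{r-1}D(32t)^{r-2}\le\ell'.
$$
Since $d_1+\dots+d_{r-1}\le L$, condition~\eqref{eq:cond} holds for the levels up to $R$, and $N\ge\eta^{-40}$.

\textit{The first round.}
A uniform set of $\lceil s2^{-2\alpha}\rceil+t$ cells contains any given $t$ cells with probability at least $2^{-2t\alpha}$. So some set $S$ of this size contains all first-round probes of at least a $2^{-2t\alpha}$ fraction of the queries. Call these queries \emph{resolved}. The contents of $S$ have at most $N2^{-\alpha}+2w^2\le\eta^3N$ bits.

Let $\Delta=2t\alpha+1\le L$. For at least a $2^{-\Delta}$ fraction of the strings $v$ of length $\lg u-L$, at least a $2^{-\Delta}$ fraction of the queries below $v$ are resolved. There are at least $u2^{-2L}\ge N$ such strings. Choose $N$ of them as the nodes of level $r-1$. Let $\rho_v$ be uniform on the states $(x,1)$ with $x$ resolved and below $v$, and let $\mu_v$ be its marginal on the window. These do not depend on the input, and the contents of $S$ determine $\Gamma(x,1)$.

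\textit{The second round.}
Apply Lemma~\ref{lem:plant} to $\rho_v$ and $\mu_v$, with $p=N/s$, $\theta=2^{-2A}$ and $M=2^{16A}$. The left side of~\eqref{eq:plant} is $8Ab_{r-1}$, and the right side is at most $3t\alpha+1+4Ab_{r-1}$, so the condition holds. As $b_{r-1}\le w\le2^A$, part~(a) shows that $\rho_y^+$ has expected mass at least $3/8$.

Draw the cuts $y_v$ independently, now according to the $\mu_v$. By Hoeffding's inequality and a union bound, there is an outcome in which the average mass of the $\rho_y^+$ is at least $1/4$ for \emph{every} possible content of $S$. Fix it, and build the random instance from the resulting nodes of level $R$.

Perform the step from the proof of Lemma~\ref{lem:main}, with $K=\lceil2^{d_{r-1}/2}/\eta^4\rceil$, but put $\nu_v=\rho'/M$. By~(b), $\nu_v(z)\le1/|\Sigma|$. So we get a snapshot at level $R$, and it is short by the same count. All its states have $k=2$, and $(1-\theta/M)^K\le\eta$. Therefore
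$$
\E\Phi_R\ge2^{-R}\cdot\frac{1/4-2\eta}{M}\ge2^{-17A-3}>(5R+2)\eta.
$$
This contradicts Lemma~\ref{lem:main}(i). Hence $t=\Omega((\ell/a)^{1/(r-1)})$, and again $t\ge1$.
\end{proof}

The proof needs correct answers only for queries below a leaf. With $r+1$ rounds, these queries take $O(1)$ probes per round: read the header of Lemma~\ref{lem:dict}, and then look up one node on each level. So the gap between constant and super-constant query time, shown in~\cite{LPP23} between two rounds and one, occurs between $r+1$ and $r$ rounds for every fixed $r$.

\begin{proof}(Theorem~\ref{thm:all}, lower bound)
Take $R=8r$, $\eps=1/2$ and $\eta=w^{-2}$. By Chebyshev's inequality, $\Pr[\Bin(R,1/2)\ge r]\ge7/9$. Since $r\ge1$ always, it suffices to rule out
$$
R\le\gamma\min\{\tau,\ \lg(1+\ell/a)/\lg t\}
$$
for a small constant $\gamma$. Assume this and let $\Lambda=\lg(\ell/a)$. Then $8\le R\lg t=O(\gamma\Lambda)$. We find parameters that satisfy~\eqref{eq:cond} and $L_R\le\ell$.

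If $\ell\le\lg n$, use the geometric choice with $D=160a$ and $\delta=1$. Then $L_R\le a2^{O(\gamma\Lambda)}\le\ell/2=\ell'$, and we are done. So let $\ell>\lg n$. In~\eqref{eq:tau} we then have $\lambda=\Theta(\Lambda)$ and $R\le\lambda$. Put $g=\lg(\lg n/a)$.

\textit{Case 1: $g\ge\max\{40,\sqrt R\}$.}
Use the geometric choice with $D=160a$ and $\delta=\min\{1,g/(4R)\}$. Then $1/\delta\le4g$, and~\eqref{eq:geo} gives $\sum_id_i\le1280\,g\,2^{g/2}a\le\frac12\lg n$. Also $1/\delta\le1+4\lambda/g$, so the fourth term of $\tau$ gives $R\lg(1/\delta)=O(\gamma\Lambda)$. Hence $L_R\le a2^{O(\gamma\Lambda)}\le\ell$.

\textit{Case 2: $g<\max\{40,\sqrt R\}$.}
Take $d_i=\lfloor\lg n/(2R)\rfloor$ and $b_i=b=\lceil32tR(1+a/\lg n)\rceil$. The first term of $\tau$ gives $d_i\ge\lg n/(4R)\ge160\lg w$. Since $\alpha_i\le a+\lg n$, condition~\eqref{eq:cond} holds. In this case $\Lg(\lg n/a)=O(\sqrt\lambda)$, so the fourth term of $\tau$ gives $R\lg R=O(\gamma\Lambda)$. The third term gives $R\lg(1+a/\lg n)=O(\gamma\Lambda)$. Hence $L_R\le b^R\lg n=a2^gb^R\le a2^{O(\gamma\Lambda)}\le\ell$.
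\end{proof}

\section{Conclusion and Open Problems}
We determined how the cell probe complexity of predecessor search depends on the number of rounds, from non-adaptive queries to fully sequential ones. Three questions remain.

First, the randomized bounds in Theorem~\ref{thm:rounds} differ by a factor $r$. This is a constant for any fixed number of rounds, and Theorem~\ref{thm:all} is tight for all $r$, but we do not know the exact order of $t$ when $r$ grows. We also leave open the randomized complexity with one round.

Second, our data structures are cell probe data structures, and Lemma~\ref{lem:closed} is non-explicit. We do not solve the problem, posed in~\cite{LPP23}, of constructing optimal non-contractive expanders explicitly. An explicit version of Lemma~\ref{lem:closed} would solve it, and would make Theorem~\ref{thm:one} explicit as well.

Third, Lemma~\ref{lem:plant} does not refer to predecessor search. It would be interesting to use it to bound the adaptivity of other problems in near-linear space.

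\begin{thebibliography}{MNSW98}

\bibitem[Ajt88]{Ajt88}
M.~Ajtai.
\newblock A lower bound for finding predecessors in Yao's cell probe model.
\newblock {\em Combinatorica}, 8(3):235--247, 1988.

\bibitem[BBK17]{BBK17}
J.~Boninger, J.~Brody, and O.~Kephart.
\newblock Non-adaptive data structure bounds for dynamic predecessor search.
\newblock In {\em FSTTCS}, 2017.

\bibitem[BBPV09]{BBPV09}
D.~Belazzougui, P.~Boldi, R.~Pagh, and S.~Vigna.
\newblock Monotone minimal perfect hashing: Searching a sorted table with $O(1)$ accesses.
\newblock In {\em SODA}, 2009.

\bibitem[BF02]{BF02}
P.~Beame and F.~E. Fich.
\newblock Optimal bounds for the predecessor problem and related problems.
\newblock {\em J. Comput. Syst. Sci.}, 65(1):38--72, 2002.

\bibitem[BGS22]{BGS22}
P.~Bille, I.~L. G{\o}rtz, and T.~Stordalen.
\newblock Predecessor on the ultra-wide word RAM.
\newblock In {\em SWAT}, 2022.

\bibitem[BL15]{BL15}
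J.~Brody and K.~G. Larsen.
\newblock Adapt or die: Polynomial lower bounds for non-adaptive dynamic data structures.
\newblock {\em Theory Comput.}, 11:471--489, 2015.

\bibitem[BMRV02]{BMRV02}
H.~Buhrman, P.~B. Miltersen, J.~Radhakrishnan, and S.~Venkatesh.
\newblock Are bitvectors optimal?
\newblock {\em SIAM J. Comput.}, 31(6):1723--1744, 2002.

\bibitem[CR04]{CR04}
A.~Chakrabarti and O.~Regev.
\newblock An optimal randomised cell probe lower bound for approximate nearest neighbour searching.
\newblock In {\em FOCS}, 2004.

\bibitem[FW93]{FW93}
M.~L. Fredman and D.~E. Willard.
\newblock Surpassing the information theoretic bound with fusion trees.
\newblock {\em J. Comput. Syst. Sci.}, 47(3):424--436, 1993.

\bibitem[LPP$^+$23]{LPP23}
K.~G. Larsen, R.~Pagh, G.~Persiano, T.~Pitassi, K.~Yeo, and O.~Zamir.
\newblock Optimal non-adaptive cell probe dictionaries and hashing.
\newblock arXiv:2308.16042.

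\bibitem[LPY16]{LPY16}
M.~Liu, X.~Pan, and Y.~Yin.
\newblock Randomized approximate nearest neighbor search with limited adaptivity.
\newblock arXiv:1602.04421, 2016.

\bibitem[MNSW98]{MNSW98}
P.~B. Miltersen, N.~Nisan, S.~Safra, and A.~Wigderson.
\newblock On data structures and asymmetric communication complexity.
\newblock {\em J. Comput. Syst. Sci.}, 57(1):37--49, 1998.

\bibitem[MNSZ22]{MNSZ22}
E.~Mossel, J.~Niles-Weed, N.~Sun, and I.~Zadik.
\newblock A second moment proof of the spread lemma.
\newblock arXiv preprint, 2022.

\bibitem[PT06]{PT06}
M.~P\u{a}tra\c{s}cu and M.~Thorup.
\newblock Time-space trade-offs for predecessor search.
\newblock In {\em STOC}, 2006. arXiv:cs/0603043.

\bibitem[PT07]{PT07}
M.~P\u{a}tra\c{s}cu and M.~Thorup.
\newblock Randomization does not help searching predecessors.
\newblock In {\em SODA}, 2007.

\bibitem[PTW10]{PTW10}
R.~Panigrahy, K.~Talwar, and U.~Wieder.
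\newblock Lower bounds on near neighbor search via metric expansion.
\newblock In {\em FOCS}, 2010.

\bibitem[RR18]{RR18}
S.~Natarajan Ramamoorthy and A.~Rao.
\newblock Lower bounds on non-adaptive data structures maintaining sets of numbers, from sunflowers.
\newblock In {\em CCC}, 2018.

\bibitem[Sni85]{Sni85}
M.~Snir.
\newblock On parallel searching.
\newblock {\em SIAM J. Comput.}, 14(3), 1985.

\bibitem[SV08]{SV08}
P.~Sen and S.~Venkatesh.
\newblock Lower bounds for predecessor searching in the cell probe model.
\newblock {\em J. Comput. Syst. Sci.}, 74(3):364--385, 2008.

\bibitem[vEB77]{vEB77}
P.~van Emde Boas, R.~Kaas, and E.~Zijlstra.
\newblock Design and implementation of an efficient priority queue.
\newblock {\em Math. Systems Theory}, 10:99--127, 1977.

\bibitem[Wil83]{Wil83}
D.~E. Willard.
\newblock Log-logarithmic worst-case range queries are possible in space $\Theta(N)$.
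\newblock {\em Inf. Process. Lett.}, 17(2):81--84, 1983.

\bibitem[Yao81]{Yao81}
A.~C. Yao.
\newblock Should tables be sorted?
\newblock {\em J. ACM}, 28(3):615--628, 1981.

\end{thebibliography}

\end{document}
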